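# Kuranishi spaces and smoothings of Calabi–Yau threefolds with isolated canonical singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** G. and M. Kapustka described the Kuranishi space of a Calabi–Yau threefold obtained by a primitive contraction of a smooth del Pezzo surface, and computed the Hodge numbers of its smoothings. We treat arbitrary isolated canonical singularities, without assuming $\mathbb Q$-factoriality. Over any choice of local smoothing components, the Kuranishi space is equidimensional of a topologically determined dimension. It contains smoothings as soon as no local Milnor fibre is homologically trivial in degree three. This criterion is also necessary for a class that includes all mixtures of complete intersection, Pfaffian and toric points. For toric points we determine the Kuranishi space including its nilpotents.

## 1. Introduction

Throughout, $Y$ is a normal projective complex threefold with $\omega_Y\cong\mathcal O_Y$, $H^1(\mathcal O_Y)=0$ and isolated canonical singularities. By duality $H^2(\mathcal O_Y)=0$. Homology has complex coefficients, and $e$ denotes the topological Euler characteristic.

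### 1.1. Previous results

Suppose $Y$ is the image of a primitive contraction of a smooth del Pezzo surface to a point $p$. G. and M. Kapustka [KK, §3] compute the Hodge numbers of the smoothings of $Y$. In degrees 5 to 8 they show that $\operatorname{Def}(Y)$ is the product of $\operatorname{Def}(Y,p)$ and a smooth germ. Their question of which surfaces can be contracted was settled in [K1, K2].

For more general $Y$, the best results I know are the following.

* **Equations.** Gross [Gr, Theorems 1.9 and 2.2] bounds the number of equations that define $\operatorname{Def}(Y)$ *set-theoretically* over the local deformation spaces.
* **The $\mathbb Q$-factorial case.** Local smoothability implies global smoothability for hypersurface points [NS], for points with smooth deformation space and for toric points [N1], and for Gross's "good" points [Gr]. Imagi [Im, Corollary 1.10] treats points whose deformation spaces have dense smoothing loci.
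* **Complete intersection points.** Without $\mathbb Q$-factoriality there are exact smoothing criteria for nodes [Fr] and terminal points [N2]. Non-nodal complete intersection points can be smoothed [Gr, FL, Te].
* **Other points.** Wuebben [W1, W2] gives an exact criterion for nodes together with anticanonical cones over $\mathbb P^1\times\mathbb P^1$ and over smooth del Pezzo surfaces of degrees 5, 6, 7. Under an extra hypothesis he proves that the part of $\operatorname{Def}(Y)$ over chosen local components is smooth. He leaves open mixtures with cones of degree at most 4, smoothness without the extra hypothesis, and the structure of the whole Kuranishi space, including nilpotents [W1, §1].

### 1.2. Notation

For $p\in\operatorname{Sing}Y$, let $D_p=\operatorname{Def}(Y,p)$, with tangent space $T^1_p$ of dimension $\tau_p$. Let $L_p$ be the link and $\ell_p=b_3(L_p)$. Put $D=\prod D_p$ and fix a classifying map $\varphi:\operatorname{Def}(Y)\to D$. We use Milnor representatives: the fibre $V_{p,s}$ over $s\in D_p$ is cut out by a closed ball, and its boundary is identified with $L_p$.

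Following [W1], a *profile* is a product $S=\prod S_p$ of reduced smoothing components $S_p\subset D_p$. Put $\operatorname{Def}_S(Y)=\varphi^{-1}(S)$. We say that $Y$ is *smoothable on $S$* if smooth fibres occur over $\operatorname{Def}_S(Y)$ arbitrarily near $0$. Every smoothing of $Y$ lies on some profile.

Let $M_p$ be the Milnor fibre of $S_p$, and let $Y^\circ$ be $Y$ minus open cone neighbourhoods of its singular points. The closed oriented 6-manifold
$$Y_S=Y^\circ\cup\bigsqcup_p M_p$$
exists whether or not $Y$ is smoothable. Put
$$R=\ker\Big(\bigoplus H_3(L_p)\to H_3(Y^\circ)\Big),\qquad N_p=\ker\big(H_3(L_p)\to H_3(M_p)\big),$$
$$R_S=R\cap\bigoplus N_p,\qquad K=R^\perp\subset\bigoplus H^3(L_p),\qquad K_S=K\cap\bigoplus N_p^\perp .$$
By Poincaré duality, $K_S$ is the space of relations $\sum\kappa_p=0$ in $H_2(Y^\circ)$ among classes $\kappa_p\in H_2(L_p)$ that bound in $M_p$.

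Let $s\in S_p$ and let $q$ be a singular point of $V_{p,s}$. Choose $s'\in S_p$ very near $s$ with smooth fibre. A small ball about $q$ cuts out a Milnor fibre $M_q\subset V_{p,s'}\cong M_p$, which we call a *Milnor piece*. It is *null* if $H_3(M_q)\to H_3(Y_S)$ is the zero map. This does not depend on the identification $V_{p,s'}\cong M_p$, because monodromy fixes $L_p$ and so extends to $Y_S$. Our criterion is:

> **(V)** Over some neighbourhood of $0$ in each $S_p$, no Milnor piece is null.

### 1.3. New results

**Theorem A.** *For every $Y$ and every profile $S$:*

1. *$\operatorname{Def}_S(Y)$ has pure dimension $\frac12b_3(Y_S)-1$.*
2. *If $z$ is a general point of any irreducible component of $\operatorname{Def}_S(Y)$, every Milnor piece at a singular point of $Y_z$ is null. In particular, if (V) holds, then smooth fibres are dense in $\operatorname{Def}_S(Y)$.*
3. *The Hodge numbers of a smoothing $Y_t$ on $S$ are determined by*
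$$h^{1,1}(Y_t)=b_2(Y)+\dim R_S,\qquad e(Y_t)=e(Y)+\sum_p\big(\ell_p+2b_p^{2,1}-2\dim S_p\big),$$
*where $b_p^{2,1}$ is the Du Bois invariant recalled in §2.*

We will see that $\dim S_p\le\tau_p-b_2(M_p)$. Call $S_p$ *regular* if equality holds, and call $S$ regular if all $S_p$ are. Call $p$ *linear* if $\tau_p=\ell_p$.

Isolated Gorenstein toric points are linear: for the cone over an $n$-gon both numbers are $n-3$ [Al]. So is the cone over the quintic del Pezzo surface, where both numbers are 4. By Lemma 6.1, every smoothing component is regular if $p$ is linear or $D_p$ is smooth. The latter case includes complete intersections and Pfaffian points of codimension three.

**Theorem B.** *If $S$ is regular, then $\operatorname{Def}_S(Y)$ is smooth, and $Y$ is smoothable on $S$ if and only if (V) holds.*

Put $r=h^1(Y,T_Y)$ and $c=\dim\operatorname{coker}(T^1_Y\to\bigoplus T^1_p)$, where $T^1_Y$ is the tangent space of $\operatorname{Def}(Y)$.

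**Theorem C.**

1. *For every $Y$, the germ $\operatorname{Def}(Y)$ is scheme-theoretically defined by $c$ equations in $D\times\mathbb C^r$.*
2. *At a linear point, periods identify $D_p$ with the germ of a possibly nonreduced cone $C_p\subset H^3(L_p)$ that depends only on the singularity. If all singular points are linear, then*
$$\operatorname{Def}(Y)\cong\Big(K\cap\prod_pC_p\Big)\times\mathbb C^r$$
*as germs of complex spaces.*

**Corollary D.** *Suppose each singular point is linear or a complete intersection. At a linear point, $S_p$ is the vector space $N_p^\perp$, and its discriminant $\Delta_p$ is a finite union of linear subspaces. The threefold $Y$ is smoothable on $S$ if and only if some $\kappa\in K_S$ has $\kappa_p\notin\Delta_p$ at every linear point.*

Theorem A restricts neither the type of the isolated singularities nor the class group. Theorems B and C and Corollary D contain the results of [KK, §3], extend the criteria of Friedman, Namikawa and Wuebben, and answer the three questions of [W1] listed above.

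I do not prove that (V) is necessary for non-regular profiles. Nor do I reprove the $\mathbb Q$-factorial theorems of Gross and Imagi, whose hypotheses are of a different kind. Section 7 explains what remains open in that case.

Several ingredients have earlier sources. Killing global obstructions with line bundles follows Gross [Gr]. Comparing with equisingular deformations at a general point follows [NS, N1]. The globalization argument in §3 is Wahl's method for surfaces [Wa]. Periods are used to prove necessity in [W1, W2].

## 2. Local Hodge theory and periods

Let $(V,p)$ be an isolated Gorenstein canonical threefold singularity, and put $U=V\setminus\{p\}$. In local arguments we drop the index $p$. Take a log resolution $\varpi:X\to V$ that is an isomorphism over $U$, with reduced exceptional divisor $E$. Put
$$\mathcal B^i=\Omega_X^i(\log E),\qquad \mathcal A^i=\mathcal B^i(-E).$$
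In this section $H^j(\mathcal A^i)$ means the stalk of $R^j\varpi_*\mathcal A^i$ at $p$, and likewise for other sheaves. For $j>0$ its dimension is the Du Bois invariant $b^{i,j}$. We write $\Omega^{[i]}$ for reflexive differentials.

We use the following standard facts; see [St] and [FL, §1].

* **(H1)** $b^{i,j}=0$ if $i+j>3$ or $i=0$.
* **(H2)** $\mathbb H^*(\mathcal A^\bullet)=0$.
* **(H3)** The complex $\mathcal B^\bullet/\mathcal A^\bullet$ computes $H^*(L)$ with its Hodge filtration, and $H^j(\mathcal B^i/\mathcal A^i)=\operatorname{Gr}_F^iH^{i+j}(L)$. Moreover $H^1(L)=H^4(L)=0$, while $H^2(L)$ and $H^3(L)$ have types $(1,1)$ and $(2,2)$.
* **(H4)** $T^1=H^1(U,T_U)$, since $V$ has depth three [Sc]. Likewise $T^1_Y=H^1(Y_{\rm reg},T)$.

The last sentence of (H3) follows from $H^{>0}(\mathcal O_E)=0$, the surjectivity of $H^k(E)\to H^k(L)$ for $k\le2$, and Poincaré duality. The next lemma is also essentially known [N1, FL].

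**Lemma 2.1.**

(a) *$b^{1,2}=0$ and $b^{2,1}\le b^{1,1}$.*

(b) *$\varpi_*\mathcal A^i=\Omega^{[i]}_V$ for $i=1,2,3$.*

(c) *$\tau=b^{1,1}+b^{2,1}+\ell$. Thus $p$ is linear if and only if $b^{1,1}=0$. In that case $d:\Omega^{[2]}_V\to\omega_V$ is surjective.*

*Proof.* The spectral sequence $E_1^{i,j}=H^j(\mathcal A^i)$ converges to zero. By (H1), no nonzero differential enters or leaves position $(1,2)$. The only one involving position $(2,1)$ is $d_1$ from $(1,1)$. This gives (a). If $b^{1,1}=0$, the same spectral sequence shows that $H^0(\mathcal A^2)\to H^0(\mathcal A^3)$ is onto.

By local duality, $H^j_E(\mathcal B^i)$ is dual to $H^{3-j}(\mathcal A^{3-i})$ for $j\le2$. Hence $H^1_E(\mathcal B^i)=0$ for $i=1,2$, so $\varpi_*\mathcal B^i=\Omega^{[i]}$. By (H3), $\varpi_*\mathcal A^i=\varpi_*\mathcal B^i$ for these $i$. For $i=3$, (b) holds because $V$ is canonical.

By (H1) and (H3), $h^1(\mathcal B^2)=b^{2,1}+\ell$ and $H^2(\mathcal B^2)=0$. The formula in (c) now follows from $T_U\cong\Omega_U^2$ and the exact sequence
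$$0\to H^1(\mathcal B^2)\to H^1(U,\Omega^2_U)\to H^2_E(\mathcal B^2)\to0.\qquad\square$$

Consider a deformation $f:\mathcal V\to(B,0)$ of $V$, with $B$ possibly nonreduced. A *volume form* is a generator $\omega$ of $\omega_{\mathcal V/B}$. Where $f$ is smooth, the relative de Rham complex resolves $f^{-1}\mathcal O_B$. So $\omega$ has a cohomology class there, and its restriction to $L$ is an element
$$\Pi\in H^3(L)\otimes\mathcal O_{B,0}.$$
We regard $\Pi$ as a map $B\to H^3(L)$, and write $\Pi_\gamma$ for its pairing with $\gamma\in H_3(L)$. The values of $\Pi_\gamma$ are the usual period integrals. The construction commutes with base change. It applies to any cycle in the smooth locus of a fibre, and cycles homologous in that locus have the same period in the local ring of the base.

**Lemma 2.2.** *We have $\Pi(0)=0$. The differential of $\Pi$ at $0$ is the Kodaira–Spencer map followed by a surjection $\pi:T^1\to H^3(L)$ that depends only on $\omega_0=\omega|_V$. If $\xi\in\mathbb H^3(U,\Omega_U^{\ge2})$ has image $\bar\xi\in H^1(U,\Omega_U^2)\cong T^1$, then $\pi(\bar\xi)$ is, up to a fixed sign, the de Rham class of $\xi$.*

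*Proof.* Every section of $\omega_V$ lies in $H^0(\mathcal A^3)$, so its class in $H^3(L)$ vanishes by (H2). This gives $\Pi(0)=0$. It also shows that the period of a first-order deformation does not depend on the chosen extension of $\omega_0$. We may therefore define $\pi$ using the semiuniversal family.

Represent $\xi$ by a Čech cocycle of closed 2-forms $\iota_{v_{ij}}\omega_0$. The vector fields $v_{ij}$ preserve $\omega_0$. So on the first-order deformation of $U$ glued by $1+\varepsilon v_{ij}$, the local copies of $\omega_0$ glue to a volume form. By Cartan's formula, its class is $[\omega_0]\pm\varepsilon[\xi]$. This proves the last assertion.

Finally, $\mathbb H^4(\mathcal A^{\ge2})=0$ by (H1). Hence $\mathbb H^3(\mathcal B^{\ge2})$ surjects onto $F^2H^3(L)=H^3(L)$. Restricting these classes to $U$ shows that $\pi$ is onto. $\square$

**Lemma 2.3.** *Suppose $p$ is linear. Then $\Pi$ embeds $\operatorname{Def}(V,p)$ in $H^3(L)$. Its image $C$ is a cone independent of the volume form, and the period map of every deformation of $V$ factors through $C$.*

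*Proof.* Fix a volume form $\omega$ on the semiuniversal family. Since $\pi$ is bijective, $\Pi$ is an embedding. Call its image $C(\omega)$.

We claim that every deformation of the pair $(V,\omega_0)$ over an Artinian base is pulled back from the semiuniversal family with its form $\omega$. Induct over small extensions. By versality, the classifying map and the isomorphism of families extend. The two volume forms then differ by $\varepsilon h\omega_0$ for some function $h$. By Lemma 2.1(c), $h\omega_0=d\iota_v\omega_0$ for a vector field $v$. The automorphism $1\pm\varepsilon v$ removes the difference, which proves the claim.

By Krull's intersection theorem, the period map of any analytic deformation of $(V,\omega_0)$ therefore factors through $C(\omega)$.

Any other volume form on the semiuniversal family is $e^h\omega$. Put $C_\lambda=C(e^{\lambda h}\omega)$. Applying the previous paragraph over $\operatorname{Def}(V,p)\times(\mathbb C,\lambda_0)$ gives $C_\lambda\subset C_{\lambda_0}$ for $\lambda$ near $\lambda_0$. These germs are isomorphic, and a surjective endomorphism of a Noetherian ring is bijective. So they are equal, and $C_\lambda$ is constant. Taking $h$ constant shows that $C$ is a cone. $\square$

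## 3. The dimension of a smoothing component

Let $W$ be a projective threefold with isolated Gorenstein canonical singularities. The map $\Omega_W^1\to\Omega_W^{[1]}$ has kernel and cokernel of finite length. As $\mathcal O_W$ has depth three, it induces isomorphisms on $\mathcal Ext^i(-,\mathcal O_W)$ for $i\le1$. As $\Omega^{[1]}_W$ has depth at least two, its higher $\mathcal Ext$ sheaves vanish. Thus
$$R\mathcal Hom(\Omega_W^{[1]},\mathcal O_W)\cong\tau_{\le1}R\mathcal Hom(\Omega^1_W,\mathcal O_W),\tag{1}$$
with cohomology sheaves $T_W$ and $\bigoplus T^1_p$.

**Lemma 3.1.** $\ e(W)=2\chi(\mathcal O_W)+2\chi(\Omega_W^{[2]})-\sum_p(\ell_p+2b_p^{2,1}).$

*Proof.* Let $n$ be the number of singular points. On a log resolution, $\mathcal A^\bullet$ computes $H_c^*(W_{\rm reg})$. Hence $e(W)=n+\sum(-1)^i\chi(\mathcal A^i)$. By (H1) and Lemma 2.1,
$$\chi(\mathcal A^0)=\chi(\mathcal O_W)-n,\qquad \chi(\mathcal A^3)=-\chi(\mathcal O_W),$$
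$$\chi(\mathcal A^i)=\chi(\Omega_W^{[i]})-\sum_p b_p^{i,1}\qquad(i=1,2).$$
Serre duality and (1) give $-\chi(\Omega_W^{[1]})=\chi(\Omega_W^{[2]})-\sum\tau_p$. Substitute and use Lemma 2.1(c). $\square$

A Milnor fibre $M$ has the homotopy type of a complex of dimension at most three. Hence $H^1(M)=H^1(L)=0$, and
$$N=\ker\big(H_3(L)\to H_3(M)\big)\cong H_4(M,L)\cong H^2(M).\tag{2}$$

**Proposition 3.2.** *A smoothing component $S$ of $(V,p)$ with Milnor fibre $M$ has*
$$\dim S=b^{2,1}+\tfrac12\big(\ell+1-e(M)\big)=b^{2,1}+\tfrac12\big(\ell+b_3(M)-b_2(M)\big).$$

*Proof.* Choose a one-parameter smoothing $\mathcal V\to\mathbb C$ on $S$. We use two published theorems.

* By Greuel–Looijenga [GL], $\dim S$ is the length of the cokernel of $T_{\mathcal V/\mathbb C}\otimes\mathcal O_V\to T_V$.
* By Looijenga [L2, Appendix], the smoothing is the germ of a flat projective family $\mathcal W\to\mathbb C$ whose central fibre $W$ has no other singular point.

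The sheaf $T_{\mathcal W/\mathbb C}\otimes\omega_{\mathcal W/\mathbb C}$ is torsion-free, hence flat over the base. It restricts to $\Omega^2_{W_t}$ for small $t\ne0$. Its restriction to $W$ injects into $T_W\otimes\omega_W=\Omega_W^{[2]}$, because a derivation with values in $t\mathcal O$ is $t$ times a derivation. Therefore
$$\chi(\Omega_W^{[2]})=\chi(\Omega^2_{W_t})+\dim S.$$
Subtracting the formulas of Lemma 3.1 for $W$ and $W_t$ gives
$$1-e(M)=e(W)-e(W_t)=2\dim S-\ell-2b^{2,1}.\qquad\square$$

## 4. Equations for the Kuranishi space

Put $\rho=b_2(Y)$, which equals $\operatorname{rank}\operatorname{Pic}Y$ by the exponential sequence. Since $H^1(\omega_Y)=0$, a generator of $\omega_Y$ extends to a volume form on the Kuranishi family. Fix one. Cycles in $R$ bound in $Y^\circ$, so
$$\Pi_\gamma:=\sum_p\Pi_{\gamma_p}=0\ \text{ in }\mathcal O_{\operatorname{Def}(Y),0}\qquad\text{for }\gamma=(\gamma_p)\in R.\tag{3}$$

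**Lemma 4.1.**

(a) *$H^0(T_Y)=H^3(T_Y)=0$, and $d\log$ identifies $\operatorname{Pic}(Y)\otimes\mathbb C$ with $H^1(\Omega_Y^{[1]})$.*

(b) *There is an exact sequence*
$$0\to H^1(T_Y)\to T^1_Y\to\bigoplus T^1_p\xrightarrow{\partial}H^2(T_Y)\to H^1(\Omega_Y^{[1]})^\vee\to0,$$
*in which the map out of $H^2(T_Y)$ is cup product. In particular $r-c=\rho-\chi(T_Y)$.*

(c) *The image of $T^1_Y\to\bigoplus T^1_p\xrightarrow{\pi}\bigoplus H^3(L_p)$ is $K$.*

*Proof.* (a) Let $X$ be a log resolution of $Y$. By Lemma 2.1(b) and Hodge symmetry, $h^0(\Omega_Y^{[i]})=h^i(\mathcal O_X)=0$ for $i=1,2$. Now $T_Y\cong\Omega_Y^{[2]}$, and $H^3(T_Y)$ is dual to $H^0(\Omega_Y^{[1]})$. This gives both vanishings.

By the Leray spectral sequence, $H^1(\Omega_Y^{[1]})$ injects into $H^1(X,\mathcal A^1)=\operatorname{Gr}_F^1H^2_c(Y_{\rm reg})$, which has dimension at most $\rho$. The map $d\log$ is injective, since its composite to $H^1(X,\Omega_X^1)$ is.

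(b) This is the local-to-global sequence of (1), combined with Serre duality. It gives $c=h^2(T_Y)-\rho$.

(c) The image lies in $K$ by (3). Conversely, $K$ is the image of $H^3(Y_{\rm reg})\to\bigoplus H^3(L_p)$. This is a morphism of mixed Hodge structures whose target has type $(2,2)$. By strictness, $K$ is the image of $F^2H^3(Y_{\rm reg})=\mathbb H^3(X,\mathcal B^{\ge2})$. Restrict these classes to $Y_{\rm reg}$ and apply (H4) and Lemma 2.2. $\square$

**Lemma 4.2.** *Let $A'\to A$ be a surjection of Artinian local algebras with one-dimensional kernel $(\varepsilon)$. A deformation $Y_A$ lifts to $A'$ if its germs at the singular points do.*

*Proof.* Choose a fine Stein cover $\{U_i\}$ in which each singular point lies in only one member. Choose lifts over the $U_i$, and isomorphisms $\theta_{ij}$ between their structure sheaves on overlaps. Write $\theta_{ij}\theta_{jk}=(1+\varepsilon v_{ijk})\theta_{ik}$. The class $o=[v_{ijk}]\in H^2(T_Y)$ is the obstruction to gluing these lifts. Changing the lifts by $\xi\in\bigoplus T^1_p$ changes $o$ by $\pm\partial\xi$.

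Every line bundle on $Y$ extends to $Y_A$, since $H^2(\mathcal O_Y)=0$. Lift the transition functions $g_{ij}$ of an extension to units $g'_{ij}$, and write
$$g'_{ij}\,\theta_{ij}(g'_{jk})=(1+\varepsilon h_{ijk})\,g'_{ik}.$$
Computing $g'_{ij}\,\theta_{ij}(g'_{jk})\,\theta_{ij}\theta_{jk}(g'_{kl})$ in two ways gives
$$v_{ijk}(\log g_{kl})=h_{jkl}-h_{ikl}+h_{ijl}-h_{ijk}.$$
Thus $o\cup[d\log g]=0$ in $H^3(\mathcal O_Y)$. By Lemma 4.1(a),(b), $o$ lies in the image of $\partial$. So a suitable choice of local lifts glues. $\square$

Adding $r$ suitable functions to $\varphi$ gives a closed embedding
$$\operatorname{Def}(Y)\hookrightarrow B:=D\times\mathbb C^r.$$
Let $P=\mathcal O_{B,0}$, with maximal ideal $\mathfrak m$, and let $J$ be the ideal of $\operatorname{Def}(Y)$. The image of $J$ in $\mathfrak m/\mathfrak m^2$ has dimension $c$.

**Proposition 4.3.** *Any $c$ elements of $J$ with independent differentials generate $J$.*

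*Proof.* Let $J'$ be the ideal they generate, and suppose $J'\ne J$. Then $J'+\mathfrak m^n\ne J+\mathfrak m^n$ for some $n\ge3$. Choose an ideal $I\supset J'+\mathfrak m^n$ of colength one in $J+\mathfrak m^n$. Put $A'=P/I$ and $A=P/(J+\mathfrak m^n)$.

The singular germs of $Y_A$ are pulled back from $D$, so they lift to $A'$. By Lemma 4.2 and versality, the projection $P/J\to A$ lifts to a homomorphism $P/J\to A'$. This lift is surjective, because $A'\to A$ is an isomorphism on cotangent spaces. It also kills $\mathfrak m^n$. Hence $\operatorname{length}A'\le\operatorname{length}A$, a contradiction. $\square$

Pull the local semiuniversal families back to $B$, and extend to them the volume forms already fixed over $\operatorname{Def}(Y)$. We choose all Milnor representatives small enough for these forms and identifications to be defined. We obtain a map
$$\Pi:B\to\bigoplus H^3(L_p),$$
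whose differential is surjective by Lemma 2.2. Together with (3) and Proposition 4.3 this gives:

> **(E)** The ideal $J$ has $c$ generators, among which are the periods $\Pi_\gamma$ for $\gamma$ in any prescribed basis of $R$.

**Proof of Theorem C.** Part 1 is Proposition 4.3, and the first sentence of part 2 is Lemma 2.3.

Suppose all singular points are linear. Then $c=\dim R$ by Lemma 4.1(c), so (E) gives $\operatorname{Def}(Y)=\Pi^{-1}(K)$ scheme-theoretically. By Lemma 2.3, $\Pi$ and the projection to $\mathbb C^r$ define a map $B\to\prod C_p\times\mathbb C^r$. It is injective on tangent spaces. It is therefore a closed embedding between isomorphic germs, hence an isomorphism. $\square$

## 5. Proof of Theorem A

**Topology.** Since $H^1(M_p)=0$, we have $H^1(Y_S)\cong H^1(Y)=0$. Since $H_4(L_p)=H_4(M_p)=0$, Mayer–Vietoris gives
$$0\to H_4(Y^\circ)\to H_4(Y_S)\to R_S\to0.$$
Here $H_4(Y^\circ)\cong H^2(Y^\circ,\partial Y^\circ)\cong H^2(Y)$. Therefore
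$$b_2(Y_S)=\rho+\dim R_S,\qquad e(Y_S)=e(Y)+\sum_p\big(e(M_p)-1\big).\tag{4}$$
A smoothing on $S$ is diffeomorphic to $Y_S$, so (4) and Proposition 3.2 prove part 3.

**Lower bound.** If $\gamma\in\bigoplus N_p$, then $\Pi_\gamma$ vanishes on $S\times\mathbb C^r$. Indeed, each $\gamma_p$ bounds in the smooth fibres, and these are dense over $S_p$.

In (E), take a basis of $R$ that extends a basis of $R_S$. Then $\operatorname{Def}_S(Y)$ is defined in the irreducible germ $S\times\mathbb C^r$ by only $c-\dim R_S$ equations. Each of its components therefore has dimension at least
$$h:=\dim S+r-c+\dim R_S.$$
We have $\chi(\mathcal O_Y)=0$ and $T_Y\cong\Omega^{[2]}_Y$. So Lemma 3.1, Proposition 3.2 and (4) give $\dim S-\chi(T_Y)=-\frac12e(Y_S)$. With Lemma 4.1(b) and (4), this yields
$$h=b_2(Y_S)-\tfrac12e(Y_S)=\tfrac12b_3(Y_S)-1.\tag{5}$$

**Upper bound.** Let $Z$ be a reduced irreducible component of $\operatorname{Def}_S(Y)$, and let $z\in Z$ be a general point near $0$. The fibre $Y_z$ satisfies our standing assumptions: an ample line bundle extends because $H^2(\mathcal O_Y)=0$, and rational singularities persist under deformation [El]. The fibres have no nonzero vector fields, so the Kuranishi family remains universal at $z$ by openness of universality [Bi, Satz 7.1]. In particular, $T_zZ\to T^1_{Y_z}$ is injective.

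Take a log resolution of the total space over the smooth locus of $Z$ that is an isomorphism where the family is smooth. By generic smoothness, near $z$ it is a simultaneous log resolution of the fibres. Let $(X,E)$ be its fibre over $z$, and put $U=X\setminus E=(Y_z)_{\rm reg}$.

Contraction with the holomorphic 3-form maps $T_X(-\log E)$ to $\mathcal A^2$. So the Kodaira–Spencer map factors as
$$T_zZ\to H^1(T_X(-\log E))\to H^1(X,\mathcal A^2)\xrightarrow{\alpha}H^1(X,\mathcal B^2)\to H^1(U,\Omega_U^2)\cong T^1_{Y_z}.$$
Hence $\dim Z\le\operatorname{rank}\alpha$.

The map $\alpha$ is $\operatorname{Gr}_F^2$ of $H^3_c(U)\to H^3(U)$. The image $H$ of the latter map is a pure Hodge structure of weight three, since the map factors through $H^3(X)$. It has $h^{3,0}=1$. By strictness and Hodge symmetry,
$$\dim Z\le\tfrac12\dim H-1.\tag{6}$$

Now move each $\varphi_p(z)$ slightly inside $S_p$ to a point with smooth fibre. This exhibits $Y_S$ as the union of $Y_z^\circ$ and Milnor pieces $M_q$, one for each $q\in\operatorname{Sing}Y_z$. Let $\nu$ be the rank of the restriction $H^3(Y_S)\to\bigoplus H^3(M_q)$. The map $H^3_c(U)\to H^3(U)$ factors through the kernel of this restriction. Thus $\dim H\le b_3(Y_S)-\nu$.

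Combining this with (5) and (6) gives
$$h\le\dim Z\le h-\nu/2.$$
So $\dim Z=h$ and $\nu=0$. These are parts 1 and 2. $\square$

## 6. Regular components

The next two lemmas are local. Here $D=\operatorname{Def}(V,p)$, and $S\subset D$ is a smoothing component with Milnor fibre $M$. Recall that the radical of the intersection form on $H_3(M)$ is the image of $H_3(L)$. By (2), it has dimension $\ell-b_2(M)$.

**Lemma 6.1.**

(a) *$\dim S\le\tau-b_2(M)$. If $S$ is regular, then it is smooth, it is the zero scheme in $D$ of the periods $\Pi_\gamma$ with $\gamma\in N$, and $\Pi:S\to N^\perp$ is a submersion.*

(b) *If $D$ is smooth, then $S$ is regular.*

(c) *The point $p$ is linear if and only if $S$ is regular and the intersection form on $H_3(M)$ is zero. In that case $\Pi$ identifies $S$ with $N^\perp$, and $b_3(M)=\dim S>0$.*

*Proof.* The zero scheme in (a) contains $S$. Its tangent space is $\pi^{-1}(N^\perp)$, which has dimension $\tau-b_2(M)$ by (2) and Lemma 2.2. This proves (a). If $D$ is smooth, then $\dim S=\tau$, so (b) follows.

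By Proposition 3.2 and Lemma 2.1(c),
$$0\le\tau-b_2(M)-\dim S=b^{1,1}-\tfrac12\big(b_3(M)-\ell+b_2(M)\big).$$
The expression in the last bracket is the rank of the intersection form. This gives the equivalence in (c). In that case $\dim S=\ell-b_2(M)=b_3(M)=\dim N^\perp$, and a smoothing component has positive dimension. $\square$

**Lemma 6.2.** *Let $S$ be regular. Fix a volume form on the pullback of the semiuniversal family to $D\times\mathbb C^k$. There is a neighbourhood $G$ of $0$ in $S\times\mathbb C^k$ such that, for every $(s,0)\in G$ and every singular point $q$ of $V_s$:*

(a) *the Milnor piece $M_q$ belongs to a regular smoothing component of $(V_s,q)$;*

(b) *if the image of $H_3(M_q)$ in $H_3(M)$ lies in the radical, and $\Gamma\subset H_3(L)$ is the preimage of this image, then the set*
$$T_\Gamma=\{x\in G:\Pi_\gamma(x)=0\text{ for all }\gamma\in\Gamma\}$$
*contains $(s,0)$, and all fibres over it are singular.*

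*Proof.* By Lemma 6.1(a), we can take $G$ to be a ball in coordinates in which $\Pi$ is a linear projection. We take it small enough that the description of $S$ as a zero scheme holds at every $s$ in question.

(a) By openness of versality, the classifying map $(D,s)\to\prod_q\operatorname{Def}(V_s,q)$ is smooth, where $q$ runs over all singular points of $V_s$. Since $S$ is smooth, $(S,s)$ is the preimage of a product of smooth smoothing components $S_q$. Hence
$$\dim(T_sD/T_sS)=\sum_q(\tau_q-\dim S_q).$$

Write $M=V_s^\circ\cup\bigsqcup M_q$. By Mayer–Vietoris, every $\gamma\in N$ is homologous in $V_s^\circ$ to a sum $\sum\gamma_q$ with $\gamma_q\in N_q$. Thus $\Pi_\gamma=\sum\Pi_{\gamma_q}$ in $\mathcal O_{D,s}$. The differentials of these $\Pi_\gamma$ cut out $T_sS$ in $T_sD$, so
$$\sum_q(\tau_q-\dim S_q)\le\sum_q\dim N_q=\sum_q b_2(M_q).$$
By Lemma 6.1(a), each $S_q$ is regular.

(b) The intersection form on $H_3(M_q)$ is zero. By part (a) and Lemma 6.1(c), $q$ is linear, and $H_3(L_q)\to H_3(M_q)$ is onto.

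Let $\psi:(S\times\mathbb C^k,(s,0))\to S_q$ be the classifying map, which is a submersion. By Lemma 2.2, the periods over $H_3(L_q)$ vanish on $\psi^{-1}(0)$. Since $q$ is linear, the common kernel of their differentials at $(s,0)$ is $\ker d\psi$. Their common zero set near $(s,0)$ is therefore exactly $\psi^{-1}(0)$.

These periods span the same space of functions near $(s,0)$ as the $\Pi_\gamma$ with $\gamma\in\Gamma$, because the two spaces of cycles have the same image in the homology of the nearby smooth fibres. So $T_\Gamma$ coincides with $\psi^{-1}(0)$ near $(s,0)$. In particular, a nonempty open subset of $T_\Gamma$ lies in the discriminant. But $T_\Gamma$ is a linear section of a ball, hence a connected manifold, and the discriminant is a closed analytic set. Thus all of $T_\Gamma$ lies in the discriminant. $\square$

**Proof of Theorem B.** By Lemmas 6.1(a) and 4.1(c), the tangent space of $\operatorname{Def}_S(Y)$ is the preimage of $K_S$ under the surjection $T^1_Y\to K$. The codimension of $K_S$ in $K$ is $\sum\dim N_p-\dim R_S$. So this tangent space has dimension
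$$\Big(\sum\tau_p+r-c\Big)-\sum b_2(M_p)+\dim R_S=h.$$
By Theorem A, $\operatorname{Def}_S(Y)$ is smooth. Sufficiency of (V) is also part of Theorem A.

Suppose (V) fails. Then for some $p$ there are null pieces $M_q\subset M_p$ over points arbitrarily near $0\in S_p$. For such a piece, the image of $H_3(M_q)$ lies in the radical of $H_3(M_p)$, since intersection numbers can be computed in $Y_S$. Apply Lemma 6.2(b) with $\mathbb C^k=\prod_{p'\ne p}S_{p'}\times\mathbb C^r$.

Every $\gamma\in\Gamma$ vanishes in $H_3(Y_S)$. By Mayer–Vietoris, $\gamma\in R+\bigoplus N_{p'}$. Hence $\Pi_\gamma$ vanishes on $\operatorname{Def}_S(Y)$. So $\operatorname{Def}_S(Y)\subset T_\Gamma$, and all its fibres are singular. $\square$

**Proof of Corollary D.** All profiles are regular by Lemma 6.1, so it remains to interpret (V).

Let $p$ be a complete intersection point that is not linear. By Lemma 6.1(b),(c), the intersection form on $H_3(M_p)$ is nonzero. The vanishing cycles of an isolated complete intersection singularity generate $H_3(M_p)$ and form one monodromy orbit up to sign [L1, Chapter 7]. Hence none of them lies in the radical. Every Milnor piece contains a vanishing cycle, since its singularity is a complete intersection and so deforms to a node. Thus no piece at $p$ is null.

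Let $p$ be linear. Then Lemma 6.2(b) applies to every piece, and $\Pi$ identifies $S_p$ with $N_p^\perp$. So in every sufficiently small ball, $\Delta_p$ is the union of the subspaces $\Gamma^\perp$ attached to the pieces over that ball. These subspaces are defined over $\mathbb Q$, so there are countably many. As $\Delta_p$ is analytic, finitely many suffice.

By Mayer–Vietoris, $K_S$ is the image of $H^3(Y_S)\to\bigoplus H^3(L_p)$. A piece at $p$ is therefore null exactly when the projection of $K_S$ to $H^3(L_p)$ lies in its subspace $\Gamma^\perp$. So (V) holds if and only if, at each linear $p$, this projection is not contained in $\Delta_p$. A complex vector space is not a finite union of proper subspaces, so this is equivalent to the stated condition. $\square$

## 7. The $\mathbb Q$-factorial case and primitive contractions

**Corollary 7.1.** *Let $Y$ be $\mathbb Q$-factorial. Then (V) is equivalent to the purely local condition that every Milnor piece near $0$ has $b_3>0$. In particular, $Y$ is smoothable on every regular profile. If all singular points are linear, then $\operatorname{Def}(Y)\cong\prod\operatorname{Def}(Y,p)\times\mathbb C^r$.*

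*Proof.* By duality, $R\cong\operatorname{coker}(H^2(Y)\to H^2(Y_{\rm reg}))$. Let $X$ be a log resolution. The map $H^2(X)\to H^2(Y_{\rm reg})$ is onto, because $H^3_E(X)\to H^3(E)$ is injective by semipurity [FL, §1]. Since $H^2(X)$ is spanned by divisor classes, $\mathbb Q$-factoriality gives $R=0$.

By Mayer–Vietoris, $H_3(M_p)\to H_3(Y_S)$ is then injective. So is $H_3(M_q)\to H_3(M_p)$, since the interiors form a Runge pair of Stein threefolds and hence $H_4(M_p,M_q)=0$. A piece is therefore null exactly when $b_3(M_q)=0$. For regular profiles this is excluded by Lemmas 6.2(a) and 6.1(c). The last assertion is Theorem C with $R=0$. $\square$

Consequently, a $\mathbb Q$-factorial $Y$ with smoothable singular points can fail to be smoothable only if some isolated Gorenstein canonical threefold singularity has a smoothing with $b_3(M)=0$. I know no such singularity, but I have not proved that none exists.

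Finally we recover [KK, §3]. Let $X\to Y$ be a primitive contraction of a smooth del Pezzo surface of degree $d$. Then $Y$ is $\mathbb Q$-factorial, and
$$h^{1,1}(X)=\rho+1,\qquad \ell=9-d,\qquad e(X)=e(Y)+\ell+2.$$
Theorem A gives
$$h^{1,1}(Y_t)=h^{1,1}(X)-1,\qquad h^{2,1}(Y_t)-h^{2,1}(X)=\dim S-b^{2,1}=\tfrac12\big(\ell+1-e(M)\big).$$

For $d\ge5$ the singularity is the anticanonical cone [Gr, §5], which is linear. Corollary 7.1 gives the product decomposition of [KK], and the jump in $h^{2,1}$ is $\dim S$. For $d=4,3,2,1$ the singularity is a complete intersection with Milnor number $9,16,27,50$. The jumps are $7,11,17,29$, as in [KK].

## References

[Al] K. Altmann, *The versal deformation of an isolated toric Gorenstein singularity*, Invent. Math. 128 (1997).

[Bi] J. Bingener, *Offenheit der Versalität in der analytischen Geometrie*, Math. Z. 173 (1980).

[El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).

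[Fr] R. Friedman, *Simultaneous resolution of threefold double points*, Math. Ann. 274 (1986).

[FL] R. Friedman, R. Laza, *Deformations of singular Fano and Calabi–Yau varieties*, arXiv:2203.04823.

[GL] G.-M. Greuel, E. Looijenga, *The dimension of smoothing components*, Duke Math. J. 52 (1985).

[Gr] M. Gross, *Deforming Calabi–Yau threefolds*, Math. Ann. 308 (1997); 2025 revision, arXiv:alg-geom/9506022.

[Im] Y. Imagi, *Deformations of compact Calabi–Yau and Fano varieties with isolated singularities*, arXiv:2609.00758.

[KK] G. Kapustka, M. Kapustka, *Primitive contractions of Calabi–Yau threefolds I*, arXiv:math/0703810.

[K1] G. Kapustka, *Primitive contractions of Calabi–Yau threefolds II*, arXiv:0707.2488.

[K2] G. Kapustka, *Projections of del Pezzo surfaces and Calabi–Yau threefolds*, arXiv:1010.3895.

[L1] E. Looijenga, *Isolated Singular Points on Complete Intersections*, LMS Lecture Note Series 77 (1984).

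[L2] E. Looijenga, *Riemann–Roch and smoothings of singularities*, Topology 25 (1986).

[N1] Y. Namikawa, *Deformation theory of Calabi–Yau threefolds and certain invariants of singularities*, J. Algebraic Geom. 6 (1997).

[N2] Y. Namikawa, *Stratified local moduli of Calabi–Yau threefolds*, Topology 41 (2002).

[NS] Y. Namikawa, J. Steenbrink, *Global smoothing of Calabi–Yau threefolds*, Invent. Math. 122 (1995).

[Sc] M. Schlessinger, *Rigidity of quotient singularities*, Invent. Math. 14 (1971).

[St] J. Steenbrink, *Du Bois invariants of isolated complete intersection singularities*, Ann. Inst. Fourier 47 (1997).

[Te] A. Tenie, *Global smoothing of singular Fano and Calabi–Yau varieties*, arXiv:2602.07615.

[Wa] J. Wahl, *Smoothings of normal surface singularities*, Topology 20 (1981).

[W1] B. J. Wuebben, *Smoothing Calabi–Yau threefolds with nodes and del Pezzo cone points*, arXiv:2610.35915.

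[W2] B. J. Wuebben, *A vanishing-cycle obstruction to smoothing Calabi–Yau threefolds*, arXiv:2610.35911.
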